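# Kernels with Uniformly Few Elements for Hitting and Packing Sets

Claude

*Autonomous unpublished manuscript*

## Abstract

In $d$-Hitting Set we must decide whether $k$ elements meet every member of a given family of sets of size at most $d$. In $d$-Set Packing we must decide whether $k$ members are pairwise disjoint. Both problems have kernels with $O(k^d)$ sets and $O(k^{d-1})$ elements. The first exponent is optimal unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$. Whether the second can be lowered for any $d\ge3$ is a long-standing question in kernelization. We answer it, and we show where the answer stops applying.

1. For every $d\ge 3$, $d$-Hitting Set has a deterministic kernel with $\tilde O(k^{1+1/d})$ elements, and $d$-Set Packing has one with $\tilde O(k^{12/7})$ elements. With randomization and one-sided error, both problems have kernels with $\tilde O(k)$ elements and $\tilde O(k^d)$ sets.
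2. Hitting or packing the $d$-cliques of a graph admits no compression to $O(k^{d-\epsilon})$ bits, and hence no kernel with $O(k^{d/2-\epsilon})$ vertices, unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$. This closes a gap left by Dell and Marx (SODA 2012) and rules out a linear-vertex kernel for Triangle Packing.

## 1 Introduction

Kernelization asks how far an instance of a hard problem can be shrunk in polynomial time, as a function of a parameter $k$. The outcome is usually measured in one of two ways. One counts bits, and for this measure lower-bound techniques [10, 15] have produced many tight results. The other counts vertices or elements, and it is far less well understood. The following two problems, in which $d\geq 3$ is fixed, show the contrast.

> **$d$-Hitting Set** (parameter $k$)
> **Input:** A family $\mathcal F$ of nonempty subsets of a universe $U$, each of size at most $d$, and an integer $k$.
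> **Question:** Is there a set of at most $k$ elements that meets every member of $\mathcal F$?

> **$d$-Set Packing** (parameter $k$)
> **Input:** A family $\mathcal F$ of $d$-element subsets of a universe $U$, and an integer $k$.
> **Question:** Does $\mathcal F$ contain $k$ pairwise disjoint sets?

Both problems have kernels with $O(k^d)$ sets [11, 12]. Neither can be compressed to $O(k^{d-\epsilon})$ bits unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$ [9, 10]. For elements, Abu-Khzam [1, 2] obtained $O(k^{d-1})$, whereas the bound on bits excludes only $O(k^{1-\epsilon})$. To our knowledge the exponent $d-1$ has not been improved for deterministic kernels. Fomin et al. [14] count the hitting version of the following question among the major open problems of the field (see also [13]).

> Are there kernels with $O(k^{d-1-\epsilon})$ elements?

Following Giannopoulou, Jansen, Lokshtanov and Saurabh [19], one may also ask for a *uniform* bound, whose exponent does not grow with $d$. Both questions have positive answers. Below, $\tilde O$ hides polylogarithmic factors, and a randomized kernel errs only on yes-instances, with probability at most $1/k$.

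**Theorem 1.** *For every fixed $d\ge3$, $d$-Hitting Set has a deterministic kernel with $\tilde O(k^{1+1/d})$ elements. It also has a randomized kernel with $\tilde O(k)$ elements and $\tilde O(k^d)$ sets.*

**Theorem 2.** *For every fixed $d\ge3$, $d$-Set Packing has a deterministic kernel with $\tilde O(k^{(3d+3)/(2d+1)})$ elements. It also has a randomized kernel with $\tilde O(k)$ elements and $\tilde O(k^d)$ sets.*

The deterministic exponents are at most $4/3$ and $12/7$, so they are below $d-1$ already for $d=3$. All bounds refer to the parameter of the input. As the definition of a kernel permits, the output parameter may be larger than $k$, though it is at most the number of output elements.

Our kernels re-encode the instance, and merely discarding sets would not suffice. Take all $(d-1)$-subsets of a $(k+d-1)$-set and extend each by a private element. The result is a no-instance of $d$-Hitting Set with $\Theta(k^{d-1})$ elements, and it becomes a yes-instance when any set is removed.

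Re-encoding destroys any graph structure behind the family, which suggests a second question.

> Do equally small kernels exist when the sets are the $d$-cliques of a graph?

In $K_d$-Transversal we must delete at most $k$ vertices of a graph to destroy all $d$-cliques. In $K_d$-Packing we must find $k$ vertex-disjoint $d$-cliques. Both can be compressed to $\tilde O(k^d)$ bits. For packing, Dell and Marx [9] excluded $O(k^{d-1-\epsilon})$ bits, leaving a gap of one in the exponent.

**Theorem 3.** *Let $d\ge3$ and $\epsilon>0$. If $K_d$-Packing or $K_d$-Transversal has a compression to $O(k^{d-\epsilon})$ bits, or a kernel with $O(k^{d/2-\epsilon})$ vertices, then $\mathsf{NP}\subseteq\mathsf{coNP/poly}$.*

Under this assumption, kernels for hitting triangles need about $k^{3/2}$ vertices, although about $k^{4/3}$ elements suffice for hitting arbitrary triples.

**Techniques.** Our encodings resemble the lower-bound construction of [19, Section 3], which rewrites a $d$-uniform set system as a matrix of $O(k^2)$ vertices, where a solution is recorded by the vertices that survive in each column. The family itself is stored in *enforcers*, each of which forbids one $d$-tuple of survivors. Enforcers are numerous, but they do not count towards the parameter, so the exponent of the matrix size is independent of $d$.

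Our upper bounds have a similar division of labour. When only elements are counted, the sets of the output are free, and they can serve as enforcers. The elements then only have to describe a solution. We let a small circuit, the *controller*, check that the description is well formed.

For hitting, a solution is described by a few rows of hash values, as in a Bloom filter [6]. Keeping a row for every hash function would give a superimposed code [20], and such codes need nearly $k^2$ positions [7]. Two steps avoid this cost. First, the solution chooses $O(\log k)$ hash functions, and the controller verifies that they are good for it. Second, each of the $d$ elements of an enforcer carries just one digit of the name of the chosen function. For packing, we hash most of the solution and record the few sets involved in collisions explicitly. For Theorem 3 we use enforcer vertices similar to those in [19], but each one stores about $k$ bits, any of which a solution can be made to read.

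Several ingredients are classical. Splitting an index into $d$ digits comes from composition arguments [9, 10]. Covering the complement of a set by subtrees of a trie appears in broadcast encryption [23]. The randomized packing kernel uses two-level hashing [16]. Lemma 3.2 uses the truth-setting ring from the hardness proof for three-dimensional matching [17]. Lemma 6.1 iterates the Behrend–Ruzsa–Szemerédi construction [4, 25], which also underlies [10].

**Related Results.** Liu and Xiao [21] improved the constant in the kernel of [1]. Hashing the universe to $O(k^2)$ values, as in color-coding [3], immediately gives a randomized kernel with $O(k^2)$ elements for $d$-Set Packing. Subquadratic kernels are known for several graph problems that are special cases with $d=3$ [5, 13], and a linear number of elements is possible for lossy kernels [14]. Moser [22] gave kernels with $O(k^{d-1})$ vertices for packing any graph on $d$ vertices. Uniform kernels for deletion to bounded treedepth, treewidth and pathwidth are studied in [18, 19, 26].

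## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$. The integer $d\ge3$ is fixed, and the $O$- and $\tilde O$-notation may depend on it.

### 2.1 Kernels and compressions

A *kernel* is a polynomial-time algorithm that maps an instance with parameter $k$ to an equivalent instance of the same problem, whose size and parameter are bounded by a function of $k$. In a *compression*, the output may be an instance of any fixed language.

**Proposition 2.1** ([11, 12]; see [8]). *An instance of $d$-Hitting Set or $d$-Set Packing can be reduced in polynomial time to an equivalent one with the same $k$ and with $O(k^d)$ sets and elements.*

Our kernels begin with this reduction. We may therefore assume that $|\mathcal F|=O(k^d)$ and $U\subseteq\{0,1\}^b$, where $1\le b=O(\log k)$. We also assume $k\ge3$, since other instances can be solved by brute force. Each $F\in\mathcal F$ is written as a fixed tuple $(z_1,\dots,z_d)$, with repetitions if $|F|<d$.

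**Proposition 2.2** ([10, 15]). *Let $t$ be a polynomial and $L$ a language. Suppose that a polynomial-time algorithm maps any $t(s)$ 3-CNF formulas, each encoded and padded to $s$ bits, to a string of length $O(t(s))$ that lies in $L$ exactly when some formula is satisfiable. Then $\mathsf{NP}\subseteq\mathsf{coNP/poly}$.*

### 2.2 Circuits and fingerprints

Our circuits have gates of fan-in at most two. The inputs and gates are called *wires*, and the *size* of a circuit is its number of wires.

**Proposition 2.3** ([24]). *Fix a deterministic multitape Turing machine. Given $n\le T$, one can construct in time polynomial in $T$ a circuit of size $O(T\log T)$ that simulates its first $T$ steps on inputs of length $n$.*

Such a machine can run merge sort in near-linear time. Hence circuits of size $\tilde O(N)$ can carry out polylogarithmically many passes that sort or scan $\tilde O(N)$ records, where each record has polylogarithmic length and takes polylogarithmic time to process. In particular, they can turn a list of members of an $N$-element set into a characteristic vector.

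Let $q$ be a prime and let $a\in\mathbb Z_q$, which we call a *seed*. The *fingerprint* of a bit string $u=u_1\cdots u_m$ is
$$h_a(u)=a^m+\sum_{i=1}^m u_ia^{i-1}\in\mathbb Z_q .$$
Distinct strings define distinct polynomials in $a$, which gives the following.

**Observation 2.4.** *Two distinct strings of length at most $b$ have the same fingerprint for at most $b$ seeds.*

Let $D_q=\{0,\dots,\lceil q^{1/d}\rceil-1\}$. A seed $a$ is determined by its $d$ digits $a[1],\dots,a[d]\in D_q$ in base $|D_q|$. All primes that we need are polynomially bounded in $k$ and can be found by trial division.

## 3 Structural results about controllers

This section shows that both problems can simulate a circuit using a linear number of elements.

**Definition 3.1.** A *controller* with a set $P$ of *ports* is a circuit with distinct output wires $w_p$ for $p\in P$ and one further output wire that signals acceptance. An input *selects* the ports whose wires have value 1. A set $Y\subseteq P$ is *admissible* if some accepted input selects exactly $Y$.

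A controller of size $s$ is described by a 3-CNF formula $\Phi$ with one variable per wire and $O(s)$ clauses. The clauses say that every gate is evaluated correctly and that the input is accepted. The admissible sets are exactly the sets $\{p: w_p=1\}$ arising from satisfying assignments of $\Phi$.

**Lemma 3.1.** *Suppose we are given a controller of size $s$ and a family $\mathcal E$ of enforcers, each a set of at most $d$ ports. In polynomial time we can construct an instance of $d$-Hitting Set with $2s$ elements and $|\mathcal E|+O(s)$ sets that is a yes-instance if and only if some admissible set meets every enforcer.*

*Proof.* For each wire $w$, create elements $w^0,w^1$ and the set $\{w^0,w^1\}$. Set the parameter to $s$. A solution must contain exactly one element of each pair, so it encodes an assignment. For each clause of $\Phi$, add the set of its literals, reading $w$ as $w^1$ and $\neg w$ as $w^0$. For each $E\in\mathcal E$, add $\{w_p^1:p\in E\}$. The solutions are the satisfying assignments whose selected ports meet every enforcer. ∎

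For packing, we divide the ports into *demand ports* and *supply ports*. We also allow a set $Z$ of extra elements that are always available. An enforcer is now a $d$-subset of $P\cup Z$ with exactly one demand port. A set $Y\subseteq P$ is *served* if its demand ports can be covered by pairwise disjoint enforcers contained in $Y\cup Z$.

**Lemma 3.2.** *Suppose we are given a controller of size $s$ and a family $\mathcal E$ of such enforcers. In polynomial time we can construct an integer $k'=O(s)$ and a family $\mathcal G$ of $O(s)$ sets of size $d$, all disjoint from $Z$, with the following properties.*

1. *The family $\mathcal G\cup\mathcal E$ contains $k'$ disjoint sets if and only if some admissible set is served.*
2. *Let $\Gamma$ be a graph on $P\cup Z$ whose $d$-cliques are exactly the enforcers. After every member of $\mathcal G$ is added to $\Gamma$ as a clique, the $d$-cliques are exactly the members of $\mathcal G\cup\mathcal E$.*

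*Proof.* Give each variable $w$ of $\Phi$ one *slot* for every clause containing it, and one more if $w$ is the wire of a port. Add unused slots so that $w$ has at least two, and number its slots cyclically. We create the following sets.

- For each slot $i$ of $w$, take an *anchor* $\alpha_{w,i}$, a *link* $\lambda_{w,i}$ and two *literal elements* $(w,i,0)$ and $(w,i,1)$. Create the *ring sets*
$$\{\alpha_{w,i},\lambda_{w,i},(w,i,0)\}\quad\text{and}\quad\{\alpha_{w,i},\lambda_{w,i+1},(w,i,1)\}.$$
- For each clause $\gamma$, take an anchor $\gamma$. For each literal "$w=\beta$" of $\gamma$, create $\{\gamma,(w,i,\beta)\}$, where $i$ is the slot of $w$ for $\gamma$.
- Let $p$ be a port and let $i$ be its slot. If $p$ is a supply port, identify it with $(w_p,i,1)$. If $p$ is a demand port, declare it an anchor and create $\{p,(w_p,i,0)\}$.

Pad each set to size $d$ with private elements. Let $\mathcal G$ be the resulting family and let $k'$ be the number of anchors.

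**(1)** Every set in $\mathcal G\cup\mathcal E$ contains exactly one anchor. Hence a packing has size $k'$ exactly when it covers all anchors.

Consider such a packing. If $\alpha_{w,i}$ is covered by its second ring set, then so is $\alpha_{w,i+1}$. Thus all anchors of $w$ use their first sets, in which case we put $w=1$, or all use their second sets, in which case we put $w=0$. The ring leaves $(w,i,\beta)$ uncovered exactly when $w=\beta$.

Since all clause anchors are covered, this assignment satisfies $\Phi$, so $Y=\{p:w_p=1\}$ is admissible. A demand port in $Y$ cannot use its set from $\mathcal G$, so an enforcer covers it. The supply ports of that enforcer are not covered by rings and therefore lie in $Y$. Hence $Y$ is served.

Conversely, take a satisfying assignment whose set $Y$ is served. Choose the corresponding ring sets, a true literal in each clause, the set from $\mathcal G$ for each demand port outside $Y$, and the enforcers serving $Y$. These sets are disjoint and cover all anchors.

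**(2)** Let $\Gamma_0$ be the union of the cliques on the members of $\mathcal G$. Distinct ports have disjoint closed neighborhoods in $\Gamma_0$. Hence every $d$-clique of $\Gamma\cup\Gamma_0$ is a clique of $\Gamma$ or of $\Gamma_0$.

A $d$-clique of $\Gamma_0$ that contains a padding element is the set to which that element belongs. The anchors, the links and the literal elements form three independent sets of $\Gamma_0$. Any other $d$-clique is therefore a triangle with one vertex of each kind, and its anchor is some $\alpha_{w,i}$. As $w$ has at least two slots, $\lambda_{w,i}$ is not adjacent to $(w,i,1)$, and $\lambda_{w,i+1}$ is not adjacent to $(w,i,0)$. So the triangle is a ring set. ∎

## 4 Uniform kernelization for $d$-Hitting Set

We first describe a candidate solution by a few rows of fingerprints, in a way that a small circuit can certify. We then add the enforcers.

### 4.1 Faithful descriptions

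Choose a prime $q$ with $6db(kb+1)\le q\le12db(kb+1)$. Put $\mu=\lceil\log_2(k^2b)\rceil$ and $\ell=d\mu$. Then $q=\tilde O(k)$ and $\ell=O(\log k)$.

Let $S\subseteq\{0,1\}^b$ with $1\le|S|\le k$. Let $\operatorname{Pre}(S)$ be the set of all prefixes of members of $S$, including the empty string and the members themselves. An *exit* of $S$ is a string of length at most $b$ that is not in $\operatorname{Pre}(S)$ but extends a member of $\operatorname{Pre}(S)$ by one bit.

There are at most $kb+1$ prefixes. Each of the at most $kb$ prefixes of length less than $b$ yields at most one exit, so there are at most $kb$ exits. Every $z\in\{0,1\}^b\setminus S$ has an exit as a prefix, namely its shortest prefix outside $\operatorname{Pre}(S)$.

**Definition 4.1.** A seed $a$ *hides* a string $u$ if $h_a(u)\in h_a(\operatorname{Pre}(S))$. A sequence of seeds $a_1,\dots,a_\ell$ is *faithful* to $S$ if every exit is hidden by $a_r$ for fewer than $\mu$ indices $r$.

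**Lemma 4.1.** *A uniformly random sequence of seeds is faithful to $S$ with probability at least $1-1/k$.*

*Proof.* By Observation 2.4, a random seed hides a given exit with probability at most $b(kb+1)/q\le1/(6d)$. The probability that this happens for at least $\mu$ indices is at most
$$\binom{d\mu}{\mu}(6d)^{-\mu}\le(e/6)^\mu\le2^{-\mu}\le\frac1{k^2b}.$$
A union bound over the exits completes the proof. ∎

Faithfulness concerns only the $\tilde O(k)$ exits, yet it controls every $d$-tuple of elements.

**Lemma 4.2.** *Let $a_1,\dots,a_\ell$ be faithful to $S$, and let $z_1,\dots,z_d\in\{0,1\}^b$. Then $S\cap\{z_1,\dots,z_d\}=\emptyset$ if and only if there are an index $r$ and prefixes $u_j$ of $z_j$ such that $a_r$ hides none of $u_1,\dots,u_d$.*

*Proof.* If $z_j\in S$, then every seed hides every prefix of $z_j$. If no $z_j$ lies in $S$, let $u_j$ be the exit that is a prefix of $z_j$. Fewer than $d\mu=\ell$ indices $r$ have a seed that hides one of these $d$ exits, so some index remains. ∎

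**Lemma 4.3.** *In time polynomial in $k$ we can construct a circuit of size $\tilde O(k)$ with the following behavior. Given a list of $k$ strings forming a set $S$, and seeds $a_1,\dots,a_\ell$, it decides whether the seeds are faithful to $S$ and outputs the characteristic vectors of the sets $h_{a_r}(\operatorname{Pre}(S))\subseteq\mathbb Z_q$.*

*Proof.* List all prefixes and all their one-bit extensions of length at most $b$. Sorting removes duplicates and identifies the exits. For each $r$, compute all fingerprints under $a_r$ and sort them together with $0,\dots,q-1$. One scan yields the characteristic vector and the exits hidden by $a_r$. Finally, sort these records by exit and count. Proposition 2.3 gives the circuit. ∎

### 4.2 Final kernelization algorithm

**Theorem 1 (restated).** *$d$-Hitting Set has a deterministic kernel with $\tilde O(k^{1+1/d})$ elements, and a randomized kernel with $\tilde O(k)$ elements and $\tilde O(k^d)$ sets.*

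*Proof.* We begin with the deterministic kernel. The ports form the set
$$P=[\ell]\times[d]\times D_q\times\mathbb Z_q .$$
The controller reads a list of $k$ strings, with repetitions allowed, which form a set $S$. It also reads seeds $a_1,\dots,a_\ell$, and accepts if they are faithful to $S$. It selects every port except those $(r,j,\delta,c)$ for which
$$\delta=a_r[j]\quad\text{and}\quad c\notin h_{a_r}(\operatorname{Pre}(S)).$$
By Lemma 4.3, its size is $\tilde O(k+|P|)=\tilde O(k^{1+1/d})$.

For every $F=(z_1,\dots,z_d)\in\mathcal F$, every $r\in[\ell]$, every $a\in\mathbb Z_q$ and all prefixes $u_j$ of $z_j$, create the enforcer
$$\{(r,j,a[j],h_a(u_j)) : j\in[d]\}.$$
There are $\tilde O(k^{d+1})$ enforcers.

**Claim.** *Let an accepted input describe $S$ and select $Y$. Then $Y$ meets every enforcer if and only if $S$ meets every member of $\mathcal F$.*

*Proof of the claim.* The displayed enforcer is disjoint from $Y$ exactly when $a[j]=a_r[j]$ and $h_a(u_j)\notin h_{a_r}(\operatorname{Pre}(S))$ for all $j$. The first condition says that $a=a_r$. The second then says that $a_r$ hides none of the $u_j$. By Lemma 4.2, some enforcer created for $F$ has this property exactly when $S\cap F=\emptyset$. ◇

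If an admissible set meets every enforcer, then the claim shows that $S\cap U$ is a solution. Conversely, a yes-instance has a nonempty set $S\subseteq\{0,1\}^b$ of size at most $k$ that meets every member of $\mathcal F$. By Lemma 4.1, some sequence of seeds is faithful to $S$, and the resulting admissible set meets every enforcer. Lemma 3.1 now produces the kernel.

For the randomized kernel, draw $a_1,\dots,a_\ell$ at random and build them into the controller. The controller reads only $S$, and still accepts only if the seeds are faithful to $S$. Its ports are the pairs $(r,c)\in[\ell]\times\mathbb Z_q$, and it selects $(r,c)$ when $c\in h_{a_r}(\operatorname{Pre}(S))$. The enforcers are the sets
$$\{(r,h_{a_r}(u_j)):j\in[d]\}$$
for all $F$, $r$ and prefixes $u_j$ as before. The controller has size $\tilde O(k)$, and there are $\tilde O(k^d)$ enforcers.

The claim again follows from Lemma 4.2, so a no-instance always yields a no-instance. For a yes-instance, fix a solution in advance. By Lemma 4.1 the controller accepts it with probability at least $1-1/k$. ∎

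## 5 Uniform kernelization for $d$-Set Packing

In this section we apply Lemma 3.2 with $Z=\emptyset$. Every port has a *position* $j\in[d]$, the demand ports are those of position 1, and every enforcer has one port of each position.

### 5.1 Recording collisions explicitly

**Lemma 5.1.** *$d$-Set Packing has a deterministic kernel with $\tilde O(k^{(3d+3)/(2d+1)})$ elements.*

*Proof.* Choose a prime $q=\Theta(k^{3d/(2d+1)})$ and put $t=\min\{k,\lceil d^2k^2b/q\rceil\}$. A solution will record $t$ sets explicitly and the remaining $k-t$ sets by fingerprints.

Fix an injection $\iota=(\iota_1,\dots,\iota_d)\colon\mathcal F\to[K]^d$ with $K=O(k)$. We view each $F\in\mathcal F$ as a string of $db$ bits, and write $F[\rho]$ for its bit $\rho$. There are two kinds of ports and enforcers.

- The *explicit ports* are the tuples $(e,\rho,j,x,\beta)\in[t]\times[db]\times[d]\times[K]\times\{0,1\}$. For all $e$, $\rho$ and $F$, create the enforcer $\{(e,\rho,j,\iota_j(F),F[\rho]):j\in[d]\}$.
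- The *hashed ports* are the tuples $(j,\delta,c)\in[d]\times D_q\times\mathbb Z_q$. For all $F=(z_1,\dots,z_d)$ and $a\in\mathbb Z_q$, create the enforcer $\{(j,a[j],h_a(z_j)):j\in[d]\}$.

The controller reads the following data:

- a seed $a$;
- for each $e\in[t]$, an index $(x_{e,1},\dots,x_{e,d})\in[K]^d$ and a string $\sigma_e$ consisting of $d$ *names* of $b$ bits each;
- values $c_{i,j}\in\mathbb Z_q$ for $i\in[k-t]$ and $j\in[d]$.

It accepts if the $td$ names are distinct, the values $c_{i,j}$ are distinct, and no $c_{i,j}$ is the fingerprint under $a$ of one of the names. It selects all ports $(e,\rho,j,x_{e,j},\sigma_e[\rho])$ and all ports $(j,a[j],c_{i,j})$. These tasks can be done by sorting, so its size is
$$\tilde O(tk+q^{1+1/d})=\tilde O(k^3/q+q^{1+1/d})=\tilde O(k^{(3d+3)/(2d+1)}).$$
By Lemma 3.2, it remains to show that some admissible set is served if and only if $\mathcal F$ contains $k$ disjoint sets.

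Suppose that an admissible set $Y$ is served. For each $e$ and $\rho$, the set $Y$ contains exactly one explicit port of each position, so these $d$ ports form an enforcer. Hence $(x_{e,1},\dots,x_{e,d})$ is the index of some $F\in\mathcal F$, and $F[\rho]=\sigma_e[\rho]$ for every $\rho$. Thus $\sigma_1,\dots,\sigma_t$ are members of $\mathcal F$, and they are disjoint because the names are distinct.

The $k-t$ hashed demand ports of $Y$ are covered by disjoint enforcers inside $Y$. The digits of the selected ports force each of these enforcers to arise from the seed $a$. Distinct hashed ports of $Y$ have distinct last coordinates. So the elements of the underlying $k-t$ sets have distinct fingerprints under $a$, and these differ from the fingerprints of the names. We have found $k$ disjoint sets.

Conversely, take $k$ disjoint sets in $\mathcal F$. By Observation 2.4 and averaging, there is a seed $a$ for which at most $\binom{dk}{2}b/q$ pairs of their elements have equal fingerprints. At most $t$ of the sets contain an element of such a pair. Record exactly $t$ sets explicitly, including all of these, and let the $c_{i,j}$ be the fingerprints of the elements of the other sets. This input is accepted, and the enforcers of the $k$ sets serve the selected ports. ∎

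### 5.2 Resolving collisions locally

**Lemma 5.2.** *$d$-Set Packing has a randomized kernel with $\tilde O(k)$ elements and $\tilde O(k^d)$ sets.*

*Proof.* Put $L=\max\{6d,\lceil2\log_2k\rceil\}$, and choose a prime $q$ with $bL^2\le q\le2bL^2$. Draw a uniformly random map $f\colon U\to[k]$, whose fibers we call *buckets*.

The ports are the tuples $(j,v,a,c)\in[d]\times[k]\times\mathbb Z_q\times\mathbb Z_q$. For every $F=(z_1,\dots,z_d)$ and all seeds $a_1,\dots,a_d$, create the enforcer
$$\{(j,f(z_j),a_j,h_{a_j}(z_j)):j\in[d]\}.$$
The controller reads a seed $a(v)$ for each $v\in[k]$, and pairs $(v_{i,j},c_{i,j})\in[k]\times\mathbb Z_q$ for $i\in[k]$ and $j\in[d]$. It accepts if these $dk$ pairs are distinct, and it selects the ports $(j,v_{i,j},a(v_{i,j}),c_{i,j})$. Using sorting, it has size $\tilde O(k)$. There are $\tilde O(k^d)$ enforcers.

Given an accepted input, define the *color* of $z\in U$ as the pair $(f(z),h_{a(f(z))}(z))$. If an enforcer lies in the selected set, then $a_j=a(f(z_j))$ for each $j$, so its ports display the colors of its elements. Distinct selected ports display distinct colors. Hence $k$ disjoint enforcers in the selected set come from $k$ disjoint members of $\mathcal F$. This holds for every $f$.

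Now fix $k$ disjoint sets. The probability that some bucket receives at least $L$ of their $dk$ elements is at most
$$k\binom{dk}{L}k^{-L}\le k(ed/L)^L\le k2^{-L}\le1/k .$$
Suppose this does not happen. In each bucket, at most $\binom L2b<q$ seeds cause a collision among these elements. We can therefore choose the seeds $a(v)$ so that all $dk$ colors are distinct. Using these colors as the pairs gives an admissible set that is served. Lemma 3.2 completes the proof. ∎

Lemmas 5.1 and 5.2 together prove Theorem 2.

## 6 Kernelization lower bounds

We build a graph that stores a table of $n^d$ bits and has only $O(n^{1+\delta})$ ports. Selecting suitable ports reads one entry of the table.

### 6.1 The construction

**Lemma 6.1.** *Fix $r\ge1$ and $\delta>0$. For every $n$ there are an integer $N$ with $n\le N=O(n^{1+\delta})$ and a map $\varphi=(\varphi_1,\dots,\varphi_r)\colon[n]^{r-1}\times[n]\to[N]^r$ with the following properties.*

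1. *For all $g\in[n]^{r-1}$ and $l\in[r]$, the map $\varphi_l(g,\cdot)$ is injective. It can be evaluated and inverted in time polylogarithmic in $n$.*
2. *If $\varphi_l(g',i')$ lies in the image of $\varphi_l(g,\cdot)$ for every $l$, then $g'=g$.*

*Proof.* Fix a large constant $D$. Given $M$, put $B=\lceil M^{1/D}\rceil$. For $y\in[M]$, let $y_0,\dots,y_{D-1}$ be the digits of $y-1$ in base $B$, and define
$$\alpha(y)=\sum_m y_m(2B)^m+(2B)^D\sum_m y_m^2=O(M^{1+2/D}).$$
This map is injective and is inverted by reading digits.

Suppose that $\alpha(x)+\alpha(y)=2\alpha(w)$. No carries occur among the lowest $D$ digits. So $x_m+y_m=2w_m$ for all $m$, and $\sum x_m^2+\sum y_m^2=2\sum w_m^2$. Hence $\sum(x_m-y_m)^2=0$, and $x=y=w$.

For $r=1$, let $\varphi(i)=i$. Now suppose that $\varphi$ has been defined for $r$, with range $[M]^r$. Append a coordinate $\gamma\in[n]$ to $g$, and replace the last output $y=\varphi_r(g,i)$ by the two outputs $\gamma+\alpha(y)$ and $\gamma+2\alpha(y)$. Property 1 is preserved.

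For Property 2, suppose that
$$\gamma'+\alpha(y')=\gamma+\alpha(x)\quad\text{and}\quad\gamma'+2\alpha(y')=\gamma+2\alpha(w),$$
where $y'=\varphi_r(g',i')$ and $x,w$ lie in the image of $\varphi_r(g,\cdot)$. Subtraction gives $\alpha(x)+\alpha(y')=2\alpha(w)$. Therefore $y'=x$ and $\gamma'=\gamma$, and induction gives $g'=g$.

The final range has size $O(n^{(1+2/D)^{r-1}})$, which suffices when $D$ is large enough. ∎

Take $\varphi$ with $r=d-1$. For a table $\tau\colon[n]^{d-2}\times[n]\times[n]\to\{0,1\}$, we define a graph $\Lambda(\tau)$ as follows.

1. Create classes $B_1,\dots,B_{d-1}$ of *blocking ports*, each a copy of $[N]$. Join all vertices in different classes.
2. Create classes $A_1,\dots,A_{d-2}$ of *probing ports*, each a copy of $[n]$, and one more class $A_{d-1}=[n]\times\{0,1\}$. Join all vertices in different probing classes.
3. For each $g\in[n]^{d-2}$ and $i\in[n]$, create an *enforcer vertex* $z_{g,i}$. Join it to $\varphi_l(g,i)\in B_l$ for $l\le d-1$, to $g_l\in A_l$ for $l\le d-2$, and to $(j,\tau(g,i,j))\in A_{d-1}$ for every $j\in[n]$.

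Let $Z$ be the set of enforcer vertices. The demand ports are the vertices of $B_1\cup A_{d-1}$. Every $d$-clique consists of one enforcer vertex together with either one port from each blocking class or one port from each probing class. In particular, it contains exactly one demand port.

A *query* $(g,i,j,\beta)$ selects the ports $g_l\in A_l$ for $l\le d-2$, the port $(j,\beta)\in A_{d-1}$, and the ports $\varphi_l(g,i')\in B_l$ for all $l$ and all $i'\ne i$. Exactly $n$ of the selected ports are demand ports.

**Lemma 6.2.** *Let $Y$ be the set selected by the query $(g,i,j,\beta)$, and let $H=\Lambda(\tau)[Y\cup Z]$. If $\tau(g,i,j)=\beta$, then $H$ contains $n$ disjoint $d$-cliques. Otherwise $H$ contains $n-1$ disjoint $d$-cliques, and $n-1$ vertices of $Z$ meet all its $d$-cliques.*

*Proof.* By Lemma 6.1, the $d$-cliques of $H$ on blocking ports are exactly the $n-1$ disjoint cliques formed by $z_{g,i'}$ and $\varphi(g,i')$ for $i'\ne i$. A $d$-clique on probing ports consists of all selected probing ports and a vertex $z_{g,i''}$ with $\tau(g,i'',j)=\beta$.

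If $\tau(g,i,j)=\beta$, the choice $i''=i$ gives one more disjoint clique. Otherwise the vertices $z_{g,i'}$ with $i'\ne i$ meet every $d$-clique. ∎

### 6.2 Composing many instances

**Lemma 6.3.** *There is an absolute constant $c_0$ for which the following holds. Fix $\delta>0$ and a positive integer $c$, and let $n=s^c$. Given $n^d$ 3-CNF formulas of $s$ bits each, one can construct in polynomial time an instance of $K_d$-Packing and an instance of $K_d$-Transversal, both with parameter $O(s^{c_0}n^{1+\delta})$. Each is a yes-instance if and only if some formula is satisfiable.*

*Proof.* Index the formulas by triples $(g,i,j)\in[n]^{d-2}\times[n]\times[n]$. For $\rho\in[s]$, let the table $\tau_\rho$ contain bit $\rho$ of every formula. We use one graph $\Lambda$ for each $\rho$.

A *guess* consists of an index $(g,i,j)$, a string $\sigma\in\{0,1\}^s$ and a truth assignment. It is *accepted* if the assignment satisfies the formula encoded by $\sigma$. It is *truthful* if $\sigma$ is the input formula with index $(g,i,j)$. Some input formula is satisfiable exactly when some accepted guess is truthful.

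In graph number $\rho$, a guess selects the ports of the query $(g,i,j,\sigma[\rho])$. Acceptance is decided by a *central circuit* of size $s^{O(1)}$. By Lemma 6.1(1), whether a given port is selected is decided by a *port circuit* of size polylogarithmic in $n$, and hence of size $O(s)$. There are $O(sN)$ ports.

**Packing.** Combine these circuits into one controller. Let $\Gamma$ be the disjoint union of the graphs $\Lambda(\tau_\rho)$, and let the enforcers be its $d$-cliques. A selected set is served exactly when it allows $n$ disjoint $d$-cliques in each of the $s$ graphs. By Lemma 6.2, this holds exactly when the guess is truthful. The two parts of Lemma 3.2 now give the required instance, whose parameter is linear in the size of the controller.

**Hitting.** Here we must ensure that violating the controller is never profitable. Describe each circuit by a 3-CNF formula as in Section 3. The central formula contains the variables of the guess and requires acceptance. The formula of a port $p$ uses these variables and private ones, among them its output $w_p$.

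Apply the standard reduction to Vertex Cover. Each variable $w$ yields an edge $w^0w^1$. Each clause yields a clique with one vertex per literal, and that vertex is joined to the literal's vertex $w^\beta$. We call the variable edges and clause cliques *blocks*.

A vertex cover omits at most one vertex from each block, and we call a block *tight* if it omits one. A tight variable block gives $w$ the value $\beta$ for which $w^\beta$ is in the cover. If a clause block and the blocks of its variables are tight, then the clause is satisfied.

Replace every vertex in a block of the central formula by $M=sn$ nonadjacent copies, and call the resulting graph $G_0$. Let $K_0$ be the sum of $|Q|-1$ over the original blocks $Q$, where central blocks are counted $M$ times.

To obtain the final graph, extend every edge of $G_0$ to a $d$-clique by adding $d-2$ private vertices. Then add the graphs $\Lambda(1-\tau_\rho)$, identifying each port $p$ with $w_p^0$. Set $k=K_0+s(n-1)$, which satisfies the claimed bound.

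Suppose that a guess is accepted and truthful. It gives a vertex cover of $G_0$ of size $K_0$ that contains exactly the unselected ports. After this cover is deleted, every remaining $d$-clique lies in one of the graphs $\Lambda(1-\tau_\rho)$. Since the tables are complemented, Lemma 6.2 shows that $n-1$ further deletions in each graph destroy all of them.

Conversely, let $X$ be a solution of size at most $k$. We may replace any added private vertex in $X$ by an endpoint of its edge, so we may assume that $X$ contains a vertex cover of $G_0$. Regard a central vertex as covered only if all its copies are in $X$. This gives a vertex cover of the graph before copying.

Every central block is tight, since otherwise $|X|\ge K_0+M>k$. The central blocks therefore encode an accepted guess. Let $Y$ be the set of ports that it selects.

If $p\in Y$ and all blocks of the formula of $p$ are tight, then they evaluate the port circuit correctly. In that case $w_p=1$ and $p=w_p^0\notin X$. So every port in $X\cap Y$ accounts for a different block that is not tight. Writing $Z$ for the set of all enforcer vertices, we obtain
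$$|X|\ge K_0+|X\cap Y|+|X\cap Z|.$$
If the guess were not truthful, Lemma 6.2 would give at least $s(n-1)+1$ disjoint $d$-cliques inside $Y\cup Z$, and hence $|X|>k$. So the guess is truthful. ∎

**Theorem 3 (restated).** *If $K_d$-Packing or $K_d$-Transversal has a compression to $O(k^{d-\epsilon})$ bits, or a kernel with $O(k^{d/2-\epsilon})$ vertices, then $\mathsf{NP}\subseteq\mathsf{coNP/poly}$.*

*Proof.* Assume that $\epsilon<1$. Choose $\delta=\epsilon/(2d)$ and an integer $c\ge2c_0d/\epsilon$. Apply Lemma 6.3 and then the compression. This maps $n^d=s^{cd}$ formulas to a string of length
$$O\big(s^{c_0d}\,n^{(1+\delta)(d-\epsilon)}\big)=O\big(s^{c_0d}\,n^{d-\epsilon/2}\big)=O(n^d),$$
so Proposition 2.2 applies.

A kernel with $O(k^{d/2-\epsilon})$ vertices gives a compression to $O(k^{d-2\epsilon})$ bits. It suffices to write down the adjacency matrix and the parameter, which may be capped at one more than the number of vertices. ∎

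## 7 Conclusion

The exponent $d-1$ in the number of elements is not inherent to $d$-Hitting Set or $d$-Set Packing. Deterministic kernels achieve exponents below 2 for every $d$, and randomized kernels achieve exponent 1 up to logarithmic factors. The corresponding clique problems behave differently, as they retain the full exponent $d$ in their bitsize.

We have not obtained a strictly linear number of elements, and our kernels do not preserve the parameter. The following questions remain open.

- Do deterministic kernels with $k^{1+o(1)}$ elements exist? Can the logarithmic factors be removed from the randomized kernels?
- Can the exponent $d-1$ be improved by a kernel whose output parameter is at most $k$?
- What is the optimal exponent for the number of vertices in kernels for Triangle Packing? By Theorem 3 and [22], it lies between $3/2$ and $2$ unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$.

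## References

1. F. N. Abu-Khzam. A kernelization algorithm for $d$-Hitting Set. *J. Comput. Syst. Sci.* 76, 2010.
2. F. N. Abu-Khzam. An improved kernelization algorithm for $r$-Set Packing. *Inf. Process. Lett.* 110, 2010.
3. N. Alon, R. Yuster, U. Zwick. Color-coding. *J. ACM* 42, 1995.
4. F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. *Proc. Natl. Acad. Sci. USA* 32, 1946.
5. S. Bessy, M. Bougeret, D. M. Thilikos, S. Wiederrecht. Kernelization for graph packing problems via rainbow matching. SODA 2023.
6. B. H. Bloom. Space/time trade-offs in hash coding with allowable errors. *Commun. ACM* 13, 1970.
7. H. Buhrman, P. B. Miltersen, J. Radhakrishnan, S. Venkatesh. Are bitvectors optimal? *SIAM J. Comput.* 31, 2002.
8. M. Cygan et al. *Parameterized Algorithms*. Springer, 2015.
9. H. Dell, D. Marx. Kernelization of packing problems. SODA 2012.
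10. H. Dell, D. van Melkebeek. Satisfiability allows no nontrivial sparsification unless the polynomial-time hierarchy collapses. *J. ACM* 61, 2014.
11. M. R. Fellows et al. Faster fixed-parameter tractable algorithms for matching and packing problems. *Algorithmica* 52, 2008.
12. J. Flum, M. Grohe. *Parameterized Complexity Theory*. Springer, 2006.
13. F. V. Fomin, T.-N. Le, D. Lokshtanov, S. Saurabh, S. Thomassé, M. Zehavi. Subquadratic kernels for implicit 3-Hitting Set and 3-Set Packing problems. *ACM Trans. Algorithms* 15, 2019.
14. F. V. Fomin, T.-N. Le, D. Lokshtanov, S. Saurabh, S. Thomassé, M. Zehavi. Lossy kernelization for (implicit) hitting set problems. ESA 2023.
15. L. Fortnow, R. Santhanam. Infeasibility of instance compression and succinct PCPs for NP. *J. Comput. Syst. Sci.* 77, 2011.
16. M. L. Fredman, J. Komlós, E. Szemerédi. Storing a sparse table with $O(1)$ worst case access time. *J. ACM* 31, 1984.
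17. M. R. Garey, D. S. Johnson. *Computers and Intractability*. Freeman, 1979.
18. A. Ghazy, J. Greilhuber, T. A. Hartmann, R. Sharma. Where treewidth and pathwidth diverge: towards a uniform kernel for Pathwidth-$\eta$ Deletion. arXiv:2608.09800.
19. A. C. Giannopoulou, B. M. P. Jansen, D. Lokshtanov, S. Saurabh. Uniform kernelization complexity of hitting forbidden minors. *ACM Trans. Algorithms* 13, 2017. arXiv:1502.03965.
20. W. H. Kautz, R. C. Singleton. Nonrandom binary superimposed codes. *IEEE Trans. Inf. Theory* 10, 1964.
21. Y. Liu, M. Xiao. A refined kernel for $d$-Hitting Set. Preprint, 2025.
22. H. Moser. A problem kernelization for graph packing. SOFSEM 2009.
23. D. Naor, M. Naor, J. Lotspiech. Revocation and tracing schemes for stateless receivers. CRYPTO 2001.
24. N. Pippenger, M. J. Fischer. Relations among complexity measures. *J. ACM* 26, 1979.
25. I. Z. Ruzsa, E. Szemerédi. Triple systems with no six points carrying three triangles. *Colloq. Math. Soc. János Bolyai* 18, 1978.
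26. R. Sharma, M. Włodarczyk. Protrusion decompositions revisited: uniform lossy kernels for reducing treewidth and linear kernels for hitting disconnected minors. STACS 2026. arXiv:2601.08424.
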